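\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\title{\bf Uniqueness in law for the It\^o SDE with nondegenerate Sobolev coefficients: the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\d{\textup{d}}
\def\ee{\varepsilon}
\def\fin{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We study the driftless It\^o SDE on $\R^d$, $d\geq3$, with a bounded and uniformly nondegenerate diffusion coefficient in $W^{1,p}_{loc}$. For every $p<d$ we construct such a coefficient, smooth outside a Cantor set of arbitrarily small dimension, for which uniqueness in law fails for every initial distribution. Hence the exponent $d$ in the known uniqueness theorems is optimal. We also show that, once the ellipticity constant is fixed, uniqueness in law persists for $p$ slightly below $d$.
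\end{abstract}

\section{Introduction}

This paper concerns the It\^o equation
\begin{equation}\label{SDE}
\d X_t=\sigma(X_t)\,\d B_t,
\end{equation}
where $B_t$ is a standard Brownian motion in $\R^d$ and $\sigma$ is a Borel function with values in the $d\times d$ matrices. The noise is bounded and nondegenerate: for some $\Lambda\geq1$,
\begin{equation}\label{ell}
\Lambda^{-1}I\leq a(x):=\sigma(x)\sigma(x)^\ast\leq\Lambda I,\quad x\in\R^d.
\end{equation}
For Lipschitz $\sigma$ the solution is strong and unique, and it forms a flow of homeomorphisms. For Borel $\sigma$, condition \eqref{ell} still provides a weak solution \cite{Krylov80}, and the problem is its uniqueness.

Equations whose coefficients have one Sobolev derivative have been much studied since the work of DiPerna and Lions \cite{DL} on ODEs. The direct method of Crippa and De Lellis \cite{CDL} was carried over to SDEs by Zhang \cite{Zhang10,Zhang13} and by Fang, Luo and Thalmaier \cite{FLT}. Luo \cite{Luo} extended it to triangular systems with partially Sobolev coefficients. In this theory $\sigma$ belongs to $W^{1,2q}_{loc}$ with $q>1$ and may be degenerate. Uniqueness is proved among solutions whose laws have densities in $L^{q/(q-1)}$, and such solutions are produced from a much stronger hypothesis, typically the exponential integrability of $|\nabla\sigma|^2$. Restrictions on the densities also appear in \cite{Figalli,LBL,RZ,CJ,Grube}. For ODEs they cannot be dropped: for $p<d$ there are divergence-free fields in $W^{1,p}$ whose integral curves are not unique for a set of starting points of positive measure \cite{BCD,Kumar}. One may hope that a nondegenerate noise rules out such behaviour, since under \eqref{ell} every solution has a density.

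Let us recall what is known under \eqref{ell}. Uniqueness in law holds if $d\leq2$ or if $a$ is continuous \cite{SV}. It holds if $a$ has vanishing mean oscillation, by the estimates of \cite{CFL}, and in particular if $\sigma\in W^{1,d}_{loc}$. In the last case Krylov \cite{Krylov21} proved that the solution is strong and pathwise unique, and in \cite{Krylov23} he allowed gradients which are small in a scale invariant Morrey norm. Uniqueness in law also survives certain countable sets of discontinuities \cite{CEF,Krylov92}, and closed sets of discontinuities whose dimension is small in terms of $d$ and $\Lambda$ \cite{Safonov94}. On the other hand, Nadirashvili \cite{Nad} showed that it can fail for measurable $a$ when $d\geq3$; see also Safonov \cite{Safonov99}. To our knowledge it has remained open whether it can fail for $\sigma\in W^{1,p}_{loc}$ with $2\leq p<d$, even for $p=2$.

We settle this question. Together with the results just quoted, our main theorem gives the following statement.
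\begin{quote}
\it For $d\geq3$, the conditions \eqref{ell} (with arbitrary $\Lambda$) and $\sigma\in W^{1,p}_{loc}$ imply uniqueness in law for \eqref{SDE} if and only if $p\geq d$.
\end{quote}
The counterexample is diagonal, equals the identity outside a ball, and is smooth outside a Cantor set of arbitrarily small dimension. Uniqueness fails for every initial distribution. One coordinate of the solution is a Brownian motion, so the system has the triangular form of \cite{Luo}. The ellipticity constant of the example tends to infinity as $p\uparrow d$. We prove that this is unavoidable: for fixed $\Lambda$, uniqueness in law holds for all $p>d-\gamma$, where $\gamma=\gamma(d,\Lambda)>0$.

From \cite{Nad,Safonov99} we take the general plan of iterating a substitution, so that two sequences of smooth coefficients differ only in the last generation and yet lead to different solutions. Our substitution does not use homogenization. We work with cells which expel the particle either along the first or along the second coordinate axis. A cell sends the particle through three smaller copies of itself, stores the three outcomes in the digits of the particle's position, and then follows the majority. As in von Neumann's construction of reliable automata \cite{vN}, the vote corrects the errors caused by the noise, so the behaviour of the deepest generation is still visible at unit scale. The number of copies is fixed while their size can be as small as we wish, and this gives the Sobolev regularity.

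The plan of the paper is the following. Section 2 describes the effect of a single layer of noise on the particle. In Section 3 nine layers are assembled into the substitution. Section 4 contains the main result, Theorem \ref{main}, and its consequences for the Fokker--Planck equation and the Dirichlet problem. The uniqueness theorem is proved in Section 5, which is independent of Sections 2--4. The appendix lists the classical estimates that we use and proves two technical lemmas.

\section{The It\^o SDE with one layer of noise}

In Sections 2--4 we fix $d\geq3$ and put $n=d-1$. A point of $\R^d$ is written $x=(y,z)$ with $y=(y^1,\ldots,y^n)$ and $z\in\R$. The $\ell^1$ and $\ell^\infty$ norms of $y$ are $|y|_1$ and $|y|_\infty$, and $e_1,\ldots,e_n$ is the standard basis of $\R^n$. Set
$$\kappa=\frac1{1000\,n},\qquad D=\{y\in\R^n:|y|_1<1\},\qquad \C=D\times(-1,1).$$
For $\ee\in[0,1]$ and $\beta\in C_c^\infty(\R^d,\R^n)$, let $X=(Y,Z)$ solve
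\begin{equation}\label{system}
\d Y^j_t=\beta^j(Y_t,Z_t)\,\d W^j_t+\sqrt\ee\,\d\tilde W^j_t\quad(1\leq j\leq n),\qquad \d Z_t=\d W^0_t,
\end{equation}
where all the driving Brownian motions are independent. The diffusion matrix is
$$a[\beta]=\textup{diag}\big(\ee+(\beta^1)^2,\ldots,\ee+(\beta^n)^2,1\big).$$
The system is invariant under Brownian scaling: $x_0+rX_{t/r^2}$ solves it with the same $\ee$ and with the coefficient $\beta((\cdot-x_0)/r)$. We denote by $\tau$ the exit time of $X$ from $\C$.

\begin{definition}\label{type}
A profile is a function $\beta\in C_c^\infty(D\times(0,1),\R^n)$. Given $\ee>0$ and $i\in\{1,2\}$, a profile is of type $i$ if
$$\E_{(y,0)}|Y^i_\tau|\geq\frac9{10}\quad\mbox{whenever }|y|_\infty\leq\kappa.$$
\end{definition}

\begin{remark}\label{rem}\rm
(i) Since $|Y^1_\tau|+|Y^2_\tau|\leq1$, no profile has both types.

(ii) The process $|Y^i_{t\wedge\tau}|$ is a bounded submartingale. Hence $\E|Y^i_\tau|\geq\theta\,\P(\sup_{t\leq\tau}|Y^i_t|\geq\theta)$ for all $\theta>0$.
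\end{remark}

Although $Z$ is a Brownian motion, it can serve as a clock, because it is unlikely to move far back while crossing levels whose gaps decrease rapidly. Put $z_1=0$, and for $1\leq k\leq9$,
$$z_{k+1}=z_k+\kappa^k,\qquad I_k=\big(z_k-\tfrac12\kappa^{k-1},\,z_{k+1}\big),\qquad J_k=\big(z_k,\,z_k+\tfrac12\kappa^k\big).$$
Then $J_k\subset I_k\subset(-1,1)$, and $I_k\cap J_l=\emptyset$ for $l\neq k$. If $Z_0=z_k$ and $T$ is the exit time of $Z$ from $I_k$, then
\begin{equation}\label{ruin}
\E T\leq1,\qquad \P(Z_T\neq z_{k+1})\leq2\kappa.
\end{equation}

Fix nonzero functions $\psi_k\in C_c^\infty(J_k)$. In the next two lemmas the process starts at $(y,z_k)$ and
\begin{equation}\label{layer}
\beta(y,z)=\lambda\,\psi_k(z)\,b(y),\qquad b\in C_c^\infty(D,\R^n).
\end{equation}
The phrase ``for $\lambda$ large and $\ee$ small'' means: for all $\lambda\geq\lambda_0$ and $0<\ee\leq\ee_0(\lambda)$, where the thresholds do not depend on $y$.

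Let $\bar Y$ be the solution with $\ee=0$ and the same $W,Z$. Conditioning on $Z$ and changing time, we have
\begin{equation}\label{clock}
\bar Y_t=U_{\lambda^2A_t},\qquad A_t=\int_0^t\psi_k(Z_s)^2\,\d s,
\end{equation}
where $U$ is independent of $Z$ and solves $\d U^j=b^j(U)\,\d\hat W^j$, $U_0=y$, for an $n$-dimensional Brownian motion $\hat W$. The law of $A_T$ does not depend on $y$ or $\lambda$, and $A_T>0$ on $\{Z_T=z_{k+1}\}$. By Gronwall's lemma, $\E\sup_{t\leq t_0}|Y_t-\bar Y_t|^2\leq C(\lambda,t_0)\,\ee$ for every $t_0$. Since $\P(T>t_0)\leq1/t_0$, for fixed $\lambda$ we get
\begin{equation}\label{close}
\sup_{t\leq T}|Y_t-\bar Y_t|\to0\quad\mbox{in probability as }\ee\to0,\mbox{ uniformly in }y.
\end{equation}

The first kind of layer rounds the position to a lattice. Fix $\chi\in C_c^\infty(D)$ equal to $1$ on $[-4\kappa,4\kappa]^n$.

\begin{lemma}[Rounding]\label{round}
Let $\delta,\rho\in(0,\kappa]$ and $b^j(y)=\chi(y)\sin(\pi y^j/\delta)$. For $\lambda$ large and $\ee$ small, and for every $|y|_\infty\leq2\kappa$, there is a random point $R\in\delta\Z^n$ with $|R-y|_\infty<\delta$ and $\E R=y$ such that, with probability at least $1-3\kappa$,
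$$Z_T=z_{k+1},\qquad Y_t\in D\ \mbox{ for }t\leq T,\qquad |Y_T-R|_\infty\leq\rho.$$
\end{lemma}

\noindent{\bf Proof.} Each $U^j$ stays in a lattice interval $[l\delta,(l+1)\delta]$ containing $y^j$, and it is constant if $y^j\in\delta\Z$. Thus $U$ stays in $[-3\kappa,3\kappa]^n$, where $\chi=1$. The martingale $\theta_t=U^j_t/\delta-l$ takes values in $[0,1]$. The function $m(t)=\E\,\theta_t(1-\theta_t)$ satisfies
$$m'(t)=-\delta^{-2}\,\E\sin^2(\pi\theta_t)\leq-\delta^{-2}m(t)^2,$$
so $m(t)\leq\delta^2/t$. Hence $R=U_\infty$ is a lattice point with the stated properties, and $\E|U^j_t-R^j|^2=\delta^2m(t)\leq\delta^4/t$. By \eqref{clock} and the independence of $U$ and $Z$,
$$\P\big(Z_T=z_{k+1},\ |\bar Y_T-R|_\infty>\rho/2\big)\leq\E\Big[1\wedge\frac{4n\delta^4}{\rho^2\lambda^2A_T}\,;\,Z_T=z_{k+1}\Big],$$
which tends to $0$ as $\lambda\to\infty$. We conclude by \eqref{ruin} and \eqref{close}. \fin

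The second kind of layer pushes the particle towards a vertex of $D$. Fix $\phi\in C_c^\infty(D)$ equal to $1$ on $\{|y|_1\leq1-\kappa\}$.

\begin{lemma}[Expulsion]\label{expel}
Let $i\in\{1,2\}$ and $b=\vartheta\,\phi\,e_i$, where $\vartheta$ is a smooth function of $y$ which does not depend on $y^i$. For $\lambda$ large and $\ee$ small, and for every $|y|_\infty\leq3\kappa$, the following holds with probability at least $1-3\kappa$: $Z_T=z_{k+1}$, $Y_t\in D$ for $t\leq T$, and
$$|Y_T-y|_\infty\leq\kappa\ \mbox{ if }\vartheta(y)=0,\qquad \sup_{t\leq T}|Y^i_t|\geq1-3n\kappa\ \mbox{ if }\vartheta(y)=1.$$
\end{lemma}

\noindent{\bf Proof.} Only the $i$-th coordinate of $U$ moves, so $\vartheta(U)$ is constant. Moreover $U$ stays in the support of $\phi$, which is compact in $D$. If $\vartheta(y)=0$, then $U\equiv y$. If $\vartheta(y)=1$, then $U^i$ is a Brownian motion up to the first time $S$ at which $|U|_1=1-\kappa$. We have $\E S\leq1$ and $|U^i_S|\geq1-\kappa-3(n-1)\kappa$. Therefore $\P(Z_T=z_{k+1},\,\lambda^2A_T<S)\to0$ as $\lambda\to\infty$, uniformly in $y$. The assertion follows from \eqref{ruin}, \eqref{clock} and \eqref{close}. \fin

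The third kind of layer contains small copies of a profile about which we know only its type. The next two estimates do not depend on the size or the smoothness of that profile.

\begin{lemma}[Confinement]\label{confine}
There is a constant $C_n\geq1$, depending only on $n$, with the following property. Let $\beta$ be a profile, $Y_0\in\bar D$ and $\zeta=\inf\{t:|Y_t|_1\geq1+\kappa\}$. Then $\P(\zeta\leq S)\leq C_n\,\ee\,\E S$ for every integrable stopping time $S$.
\end{lemma}

\noindent{\bf Proof.} The function $\Psi(y)=\sum_{e\in\{-1,1\}^n}(e\cdot y-1)_+^3$ is of class $C^2$, and $\Psi(y)\geq(|y|_1-1)^3_+$. It vanishes on $\bar D$ together with its first and second derivatives, while $\beta$ vanishes for $y\notin D$. So $\beta$ does not contribute to It\^o's formula for $\Psi(Y_t)$, and
$$\kappa^3\,\P(\zeta\leq S)\leq\E\,\Psi(Y_{\zeta\wedge S})\leq\frac\ee2\,\E S\sup_{|y|_1\leq2}\Delta\Psi(y).$$
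This proves the lemma. \fin

\begin{lemma}[Passage through a copy]\label{call}
Let $c\in\R^n$, $0<\delta<\kappa^k/2$ and $C_n\ee\leq\kappa\delta^2$. Let $\beta$ be a profile of type $i$, and suppose that the coefficient in \eqref{system} equals $\beta\big((y-c)/\delta,(z-z_k)/\delta\big)$ on $\{|y-c|_1\leq2\delta\}\times I_k$. Assume $Z_0=z_k$ and $|Y_0-c|_\infty\leq\kappa\delta$. Put $V_t=(Y_t-c)/\delta$ and
$$\Gamma=\big\{Z_T=z_{k+1},\ |V_t|_1<1+\kappa\mbox{ for all }t\leq T\big\}.$$
Then $\P(\Gamma)\geq1-3\kappa$ and $\E\big[1+\kappa-|V^i_T|\,;\,\Gamma\big]\leq\frac1{10}+\kappa$.
\end{lemma}

\noindent{\bf Proof.} Let $\zeta$ be the first time at which $|V|_1=1+\kappa$. Up to time $T\wedge\zeta$, the process is a rescaled solution of \eqref{system} with profile $\beta$. In the rescaled time, $T$ has mean at most $\delta^{-2}$. Lemma \ref{confine} gives $\P(\zeta\leq T)\leq\kappa$, and the first claim follows from \eqref{ruin}.

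The exit time $\tau'$ from $(c,z_k)+\delta\,\C$ does not exceed $T\wedge\zeta$. Since $|V^i|$ is a submartingale and $\beta$ is of type $i$, we have $\E|V^i_{T\wedge\zeta}|\geq\E|V^i_{\tau'}|\geq9/10$. Finally, $1+\kappa-|V^i_{T\wedge\zeta}|$ is nonnegative, and on $\Gamma$ it equals $1+\kappa-|V^i_T|$. \fin

\section{An intermediate result}

We now build a substitution which preserves both types.

\begin{proposition}\label{subst}
Let $0<s<1$. There exist $\ee\in(0,\kappa/(10C_n)]$, a profile $\beta_\ast$ and maps $F_j(x)=x_j+r_jx$, $r_j>0$, $1\leq j\leq N$, such that:
\begin{itemize}
\item[\rm(i)] the sets $F_j(\bar\C)$ are pairwise disjoint, lie in $D\times(0,1)$, and do not meet the support of $\beta_\ast$;
\item[\rm(ii)] $\sum_{j=1}^Nr_j^s<1$;
\item[\rm(iii)] there is a profile of each type;
\item[\rm(iv)] if $\beta$ is a profile of type $i$, then so is
$\Phi\beta:=\beta_\ast+\sum_{j=1}^N\beta\circ F_j^{-1}$.
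\end{itemize}
\end{proposition}

\noindent{\bf Proof.} The proof has three steps.

{\it Step 1. The construction.} Let $N=3^n+3^{2n}+3^{3n}$. For an integer $M\geq10$ put
$$\delta_l=\kappa M^{-l}\quad(0\leq l\leq3),\qquad\rho=\kappa\delta_3.$$
We fix $M$ so large that $N\delta_1^s<1$ and $\delta_1<\kappa^9/2$. Define
$$S_l=\big\{\delta_0\xi_0+\cdots+\delta_l\xi_l:\ \xi_0,\ldots,\xi_l\in\{-1,0,1\}^n\big\}\subset\delta_l\Z^n.$$
This set has $3^{n(l+1)}$ points, all satisfying $|c|_\infty\leq10\kappa/9$.

For $c\in S_3$, the first coordinate $c^1$ determines the digits $\xi^1_0,\ldots,\xi^1_3$. For $l=1,2,3$ we say that the $l$-th \emph{vote} is $1$ if $\xi^1_l\neq0$, and $2$ if $\xi^1_l=0$. The \emph{verdict} of $c$ is the majority of its three votes. Points with different verdicts have first coordinates at distance at least $\delta_3>2\rho$. Hence there is a smooth function $\vartheta$ of $y^1$ alone such that, for $c\in S_3$ and $|y^1-c^1|\leq\rho$,
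$$\vartheta=0\ \mbox{ if the verdict of $c$ is }1,\qquad\vartheta=1\ \mbox{ if the verdict of $c$ is }2.$$

We fill the nine intervals $J_k$ as follows.
\begin{itemize}
\item Layer $k=2l+1$, $0\leq l\leq3$, is the rounding layer of Lemma \ref{round} with mesh $\delta_l$ and precision $\rho$.
\item Layer $k=2l$, $1\leq l\leq3$, consists of copies of $\beta$. The corresponding maps $F_j$ are $x\mapsto(c,z_{2l})+\delta_lx$, $c\in S_{l-1}$.
\item Layer $8$ is \eqref{layer} with $b=\vartheta\phi\,e_2$, and layer $9$ is \eqref{layer} with $b=\phi\,e_1$.
\end{itemize}
Let $\beta_\ast$ be the sum of the layers $1,3,5,7,8,9$. There are $N$ maps, each of ratio at most $\delta_1$, so (ii) holds. Distinct points of $S_{l-1}$ are at $\ell^\infty$-distance at least $M\delta_l$, and $[z_{2l}-\delta_l,z_{2l}+\delta_l]\subset I_{2l}\cap(0,1)$. These facts give (i).

Next we choose $\lambda$ large and then $\ee$ small, so that $10C_n\ee\leq\kappa\delta_3^2$ and Lemmas \ref{round} and \ref{expel} apply to the six layers of $\beta_\ast$ and to the two profiles $\lambda\psi_1\phi\,e_i$, $i=1,2$. By Lemma \ref{expel} and Remark \ref{rem}(ii), the profile $\lambda\psi_1\phi\,e_i$ is of type $i$. This is (iii). None of these choices involves $\beta$.

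{\it Step 2. The first seven layers.} Let $\beta$ be of type $i$, and let $X$ solve \eqref{system} with the profile $\Phi\beta$, starting from $(y,0)$ with $|y|_\infty\leq\kappa$. Stage $k$ begins when $Z$ first hits $z_k$, and ends when $Z$ next leaves $I_k$. On $\R^n\times I_k$ the profile $\Phi\beta$ coincides with layer $k$. By the strong Markov property, the lemmas of Section 2 therefore apply to stage $k$ conditionally on the past.

Put $c_{-1}=0$. We define success inductively, assuming that all earlier stages have succeeded.
\begin{itemize}
\item Stage $2l+1$ succeeds if it ends at height $z_{2l+2}$, if $Y$ stays in $D$, and if $Y$ ends within $\ell^\infty$-distance $\rho$ of a point $c_l=c_{l-1}+\delta_l\xi_l$ with $\xi_l\in\{-1,0,1\}^n$. This point is unique and belongs to $S_l$.
\item Stage $2l$ succeeds if the event $\Gamma$ of Lemma \ref{call} occurs, with $c=c_{l-1}$ and $\delta=\delta_l$.
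\end{itemize}
During successful stages $X$ stays in $\C$.

Stage $2l$ starts within distance $\rho\leq\kappa\delta_l$ of $c_{l-1}$, and the other copies do not meet $\{|y-c_{l-1}|_1\leq2\delta_l\}\times I_{2l}$. By Lemma \ref{call} it fails with conditional probability at most $3\kappa$.

Stage $2l+1$ starts from a position $c_{l-1}+\delta_lv$ in $[-2\kappa,2\kappa]^n$, where $|v|_\infty\leq1$ if $l=0$, and $|v|_1<1+\kappa$ if $l\geq1$. Note that $c_{l-1}\in\delta_l\Z^n$. The properties $|R-y|_\infty<\delta$ and $\E R=y$ in Lemma \ref{round} determine the law of each coordinate of $R$, and they give
\begin{equation}\label{digit}
\P\big(|R-c_{l-1}|_\infty>\delta_l\big)\leq\sum_j(|v^j|-1)_+\leq\kappa,\qquad \P\big(R^1\neq c^1_{l-1}\big)=|v^1|\wedge1.
\end{equation}
So this stage fails with conditional probability at most $4\kappa$. Altogether the first seven stages succeed with probability at least $1-25\kappa$.

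Now let $l\in\{1,2,3\}$, and call the $l$-th vote wrong if it differs from $i$. By \eqref{digit}, the point $R$ gives the wrong vote with probability $(1-|v^1|)_+$ if $i=1$, and with probability at most $|v^1|$ if $i=2$. Since $|v|_1<1+\kappa$, in both cases this probability is at most $1+\kappa-|v^i|$. If stage $2l+1$ succeeds and the event of Lemma \ref{round} occurs, then $c_l=R$. Averaging over $v$ by Lemma \ref{call}, we obtain, conditionally on the past at the beginning of stage $2l$,
$$\P\big(\mbox{stages $2l$ and $2l+1$ succeed and the $l$-th vote is wrong}\big)\leq\frac1{10}+4\kappa\leq\frac18.$$
A wrong verdict needs two wrong votes, and there are three pairs of votes. Hence, with probability at least $1-25\kappa-3/64$, the first seven stages succeed and the verdict of $c_3$ is $i$.

{\it Step 3. The last two layers.} On the event just described, stage $8$ starts within distance $\rho$ of $c_3$. If $i=2$, then $\vartheta=1$ at the starting point. By Lemma \ref{expel}, with conditional probability at least $1-3\kappa$, $|Y^2|$ reaches $1-3n\kappa$ before time $\tau$.

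If $i=1$, then $\vartheta=0$ at the starting point. With conditional probability at least $1-3\kappa$, stage $8$ remains in $\C$ and ends at height $z_9$ with $|Y|_\infty\leq3\kappa$. In stage $9$, again with conditional probability at least $1-3\kappa$, $|Y^1|$ reaches $1-3n\kappa$ before time $\tau$.

In both cases Remark \ref{rem}(ii) gives
$$\E|Y^i_\tau|\geq(1-3n\kappa)\Big(1-\frac3{64}-31\kappa\Big)>\frac9{10},$$
because $3n\kappa=0.003$ and $\kappa\leq1/2000$. This proves (iv). \fin

\section{SDE with subcritical Sobolev coefficients}

We can now prove the main result.

\begin{theorem}[Non-uniqueness]\label{main}
Let $d\geq3$ and $0<s<1$. There exist a compact set $K\subset\R^d$ of Hausdorff dimension at most $s$ and a bounded diagonal matrix-valued function $\sigma\geq I$, smooth on $\R^d\setminus K$ and equal to $I$ outside a ball, such that:
\begin{itemize}
\item[\rm(i)] $\sigma-I\in W^{k,p}(\R^d)$ for all integers $k\geq1$ and all $p\geq1$ with $kp\leq d-s$;
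\item[\rm(ii)] for every probability measure $\nu$ on $\R^d$, equation \eqref{SDE} has two weak solutions with initial law $\nu$ whose laws at time $t=11$ are different.
\end{itemize}
\end{theorem}

\noindent{\bf Proof.} We use the objects of Proposition \ref{subst} and construct $\sigma$ equal to $a[0]^{1/2}$ outside $\C$. The linear change of variables $(y,z)\mapsto(y/\sqrt\ee,z)$ then gives the normalization in the statement.

{\it Step 1. The coefficient.} For a word $w=(j_1,\ldots,j_m)$ of length $|w|=m\geq0$, let $F_w=F_{j_1}\circ\cdots\circ F_{j_m}$ and $r_w=r_{j_1}\cdots r_{j_m}$. Set
$$K_m=\bigcup_{|w|=m}F_w(\bar\C),\qquad K=\bigcap_mK_m,\qquad \beta_\infty=\sum_w\beta_\ast\circ F_w^{-1},$$
and let $a=a[\beta_\infty]$, $\sigma=a^{1/2}$. By Proposition \ref{subst}(i), the terms of the series have disjoint supports, and the series is locally finite outside $K$. So $a$ is bounded, uniformly elliptic and smooth outside $K$.

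Put $\theta=\sum_jr_j^s<1$. Then $\sum_{|w|=m}r_w^s=\theta^m$. It follows that $K$ has zero $s$-dimensional Hausdorff measure, and that the projection of $K_m$ on the $z$-axis has length at most $2\theta^m$. Furthermore,
$$\sigma-a[0]^{1/2}=\sum_wh\circ F_w^{-1},\qquad h=a[\beta_\ast]^{1/2}-a[0]^{1/2}\in C_c^\infty.$$
If $kp\leq d-s$, scaling and the disjointness of the supports give
\begin{equation}\label{sob}
\Big\|\sum_{|w|=m}h\circ F_w^{-1}\Big\|^p_{W^{k,p}}\leq\|h\|^p_{W^{k,p}}\sum_{|w|=m}r_w^{d-kp}\leq\|h\|^p_{W^{k,p}}\,\theta^m.
\end{equation}
Thus the series converges in $W^{k,p}$, which proves (i).

Let $\beta_i$ be a profile of type $i$, and put $\beta_{m,i}=\Phi^m\beta_i$, that is,
$$\beta_{m,i}=\sum_{|w|<m}\beta_\ast\circ F_w^{-1}+\sum_{|w|=m}\beta_i\circ F_w^{-1}.$$
These profiles are uniformly bounded and equal $\beta_\infty$ outside $K_m$. By Proposition \ref{subst}(iv), $\beta_{m,i}$ is of type $i$ for every $m$.

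{\it Step 2. The type can be read at a fixed time.} Let $O=\{|y|_\infty<\kappa/2,\ -r_0<z<0\}$. All profiles vanish for $z\leq0$. So we can fix $r_0>0$, independently of the profile, such that from any point of $O$ the process hits $[-\kappa,\kappa]^n\times\{0\}$ before time $\tau$ with probability at least $0.99$.

Consider a profile of type $i$ and a starting point $x\in O$. Then $\E_x|Y^i_\tau|\geq0.89$. Since $\E_x\tau\leq1$, we have $\P_x(\tau>10)\leq0.1$. With $\zeta\geq\tau$ as in Lemma \ref{confine},
$$\E_x|Y^i_{10\wedge\zeta}|\geq\E_x|Y^i_{10\wedge\tau}|\geq0.79,\qquad\P_x(\zeta\leq10)\leq\kappa.$$
Let $f(y,z)=|y^1|\wedge1$. As $|Y_{10\wedge\zeta}|_1\leq1+\kappa$, we obtain
\begin{equation}\label{read}
\begin{aligned}
\E_xf(X_{10})&\geq0.79-2\kappa>2/3&&\mbox{if }i=1,\\
\E_xf(X_{10})&\leq0.21+2\kappa<1/3&&\mbox{if }i=2.
\end{aligned}
\end{equation}

{\it Step 3. Two solutions.} Let $X^{m,1}$ solve \eqref{system} with the profile $\beta_{m,1}$ and initial law $\nu$. Let $X^{m,2}$ coincide with $X^{m,1}$ up to time $1$, and at all times if $X^{m,1}_1\notin O$. If $X^{m,1}_1\in O$, let $X^{m,2}$ continue after time $1$ with the profile $\beta_{m,2}$. By \eqref{read} and the support theorem (A4) of the appendix,
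\begin{equation}\label{gap}
\E f(X^{m,1}_{11})-\E f(X^{m,2}_{11})\geq\tfrac13\,\P(X^{m,1}_1\in O)\geq c>0,
\end{equation}
where $c$ does not depend on $m$. The coefficients are uniformly bounded, so along a subsequence $X^{m,1}$ and $X^{m,2}$ converge in law to continuous processes $X^1$ and $X^2$. By \eqref{gap}, $X^1_{11}$ and $X^2_{11}$ have different laws.

It remains to identify the limits. The diffusion matrix of $X^{m,i}$ equals $a(X^{m,i}_t)$ unless $X^{m,i}_t\in K_m$. The last coordinate is a Brownian motion, so the expected time spent in $K_m$ before time $t$ is at most $C\sqrt t\,\theta^m$. Hence, for $\varphi\in C_c^\infty(\R^d)$, the functional
$$\varphi(X_t)-\varphi(X_0)-\frac12\int_0^t(a:\nabla^2\varphi)(X_u)\,\d u$$
evaluated on $X^{m,i}$ is a martingale up to an error which tends to $0$ in $L^1$. This functional is bounded, and it is continuous at every path which spends zero time in $K$. Almost every path of $X^i$ has this property, because its last coordinate is again a Brownian motion. Therefore $X^1$ and $X^2$ solve the martingale problem for $a$, and they are weak solutions of \eqref{SDE}. \fin

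\begin{corollary}\label{cor}
Let $d\geq3$ and $1\leq p<d$. There is $\sigma\in W^{1,p}_{loc}$ satisfying \eqref{ell} with the following properties.
\begin{itemize}
\item[\rm(i)] Pathwise uniqueness for \eqref{SDE} fails from every starting point.
\item[\rm(ii)] For every initial probability measure, the equation $\partial_t\mu_t=\frac12\sum_{i,j}\partial_i\partial_j(a^{ij}\mu_t)$ has two different weakly continuous probability solutions. Both have densities in $L^{1+1/d}((0,t_0)\times\R^d)$ for all $t_0$.
\item[\rm(iii)] There are two sequences $a_{m,1},a_{m,2}$ of smooth matrices, with a common ellipticity constant, both converging to $a$ in $W^{1,p}_{loc}$, such that the solutions of
$$a_{m,i}:\nabla^2u_{m,i}=0\ \mbox{ in }\C,\qquad u_{m,i}=|y^1|\ \mbox{ on }\partial\C$$
satisfy $u_{m,1}(0)\geq9/10$ and $u_{m,2}(0)\leq1/10$ for all $m$.
\end{itemize}
\end{corollary}

\noindent{\bf Proof.} Take $s\leq d-p$ and the coefficient constructed above, before the change of variables. Assertion (i) follows from the Yamada--Watanabe theorem. For (ii) we take the marginals of the two solutions and apply Krylov's estimate (A3). For (iii) let $a_{m,i}=a[\beta_{m,i}]$. These matrices converge to $a$ by the computation \eqref{sob}. Moreover $u_{m,i}(0)=\E_0|Y^1_\tau|$, so the bounds follow from Definition \ref{type} and Remark \ref{rem}(i). \fin

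\begin{remark}\rm
The example is a triangular system as in \cite{Luo}, with $x_1=z$, $x_2=y$ and no drift. For $2<2q\leq d-s$ it satisfies the hypotheses (H1)--(H3) of that paper, and in (H4) every term other than $|\nabla_{x_2}\sigma_2|^2$ is bounded. So Sobolev regularity and nondegeneracy cannot replace the hypothesis on this term. Corollary \ref{cor}(ii) also shows that the integrability required of the densities in \cite{RZ} cannot be removed. Our two solutions are weak solutions, and we do not claim that they are strong.
\end{remark}

\section{Uniqueness in law slightly below the critical exponent}

In this section $d\geq2$ and $\Lambda$ is fixed. We denote by $\A$ the convex set of symmetric matrices with eigenvalues in $[\Lambda^{-1},\Lambda]$, and by $B(r)$ the ball of radius $r$ centered at the origin.

\begin{theorem}[Uniqueness]\label{unique}
There is $\gamma=\gamma(d,\Lambda)\in(0,1)$ such that, if $\sigma$ satisfies \eqref{ell} and $\sigma\in W^{1,p}_{loc}$ for some $p>d-\gamma$, then uniqueness in law holds for \eqref{SDE} for every initial distribution.
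\end{theorem}

The set where such a coefficient is discontinuous may be dense, so the theorem is not contained in \cite{Safonov94}. The proof does rest on the principle behind \cite{CEF,Krylov92,Safonov94}, that a change of the coefficients in one small ball has a small effect. We first prove it in the form we need.

Fix a ball $G$ and a function $g\in C^\infty(\R^d)$. For $a'\in C(\bar G,\A)$ let $u[a']\in W^{2,d}(G)$ be the solution of $a':\nabla^2u=0$ in $G$ with $u=g$ on $\partial G$; see (A1). Below, $C$ depends only on $d,\Lambda,G,g$, and $c\in(0,1)$ only on $d,\Lambda$.

\begin{lemma}[Change in one ball]\label{oneball}
There is $\gamma=\gamma(d,\Lambda)\in(0,1)$ such that, if $a',a''\in C(\bar G,\A)$ coincide outside a ball of radius $r$, then $\sup_G|u[a']-u[a'']|\leq Cr^\gamma$.
\end{lemma}

\noindent{\bf Proof.} Write $u=u[a']$ and $u'=u[a'']$. By symmetry it suffices to bound $M=\max(u-u')$, which we may assume positive. By the maximum principle, $M$ is attained in the closure of the given ball. We take the maximum point as the origin and double $r$, so that $a'=a''$ outside $B(r)$. Let $4R$ be the distance from $0$ to $\partial G$. The H\"older estimate (A1) gives $M\leq CR^\alpha$. We shall take $\gamma\leq\alpha$, so we may assume $R\geq8r$.

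The function $v=M-u+u'$ is nonnegative, equals $M$ on $\partial G$, and solves $a':\nabla^2v=0$ in $G\setminus\bar B(r)$. Let $4Re$ be a nearest point of $\partial G$. Since $e\cdot x\leq4R$ on $G$, the maximum principle yields $v(x)\geq M(e\cdot x-r)/(4R)$, and so $v(Re)\geq M/8$. By Harnack's inequality, $v>0$ in $B(4R)\setminus\bar B(r)$ and $v\geq cM$ on $\partial B(R)$. Put $w=u-u(0)$ and
$$q(t)=\max_{|x|=t}\frac{|w(x)|}{v(x)},\qquad 2r\leq t\leq R.$$
Then
\begin{equation}\label{q0}
q(R)\leq CR^\alpha/M.
\end{equation}
By the maximum principle, each of the functions $w$ and $w+v=u'-u'(0)$ vanishes somewhere on every sphere $\partial B(t)$. At a zero of $w+v$ we have $|w|=v$. Thus
\begin{equation}\label{q1}
q(t)\geq1.
\end{equation}

Next we bound $q$ on the whole interval. In $B(R)\setminus B(2r)$ the maximum principle gives $\pm w\leq\max_{\bar B(2r)}(\pm w)+q(R)\,v$. Consequently
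$$\mathop{\rm osc}_{B(4r)}u\leq\mathop{\rm osc}_{B(2r)}u+2q(R)\max_{\partial B(4r)}v.$$
Harnack's inequality gives ${\rm osc}_{B(2r)}u\leq(1-c)\,{\rm osc}_{B(4r)}u$ and $\max_{\partial B(4r)}v\leq C\min_{\partial B(2r)}v$. Hence $q(2r)\leq Cq(R)$. Applying the maximum principle to $Cq(R)v\pm w$, we find
\begin{equation}\label{q2}
q(t)\leq Cq(R),\qquad2r\leq t\leq R.
\end{equation}

Finally let $4r\leq t\leq R/2$ and $Q=\max\{q(t/2),q(2t)\}$. The solutions $Qv\pm w$ are nonnegative in $B(2t)\setminus B(t/2)$, and they equal $Qv$ at a zero of $w$ on $\partial B(t)$. By Harnack's inequality for them and for $v$, we have $Qv\pm w\geq cQv$ on $\partial B(t)$. This means
$$q(t)\leq(1-c)\max\{q(t/2),q(2t)\}.$$
Starting from \eqref{q2}, induction gives $q(t)\leq C(1-c)^lq(R)$ for $2^{l+1}r\leq t\leq2^{-l}R$. We take the largest $l$ for which this interval is nonempty. Then \eqref{q0} and \eqref{q1} give $M\leq C(r/R)^{\gamma'}R^\alpha$ with $\gamma'=\gamma'(d,\Lambda)>0$. The lemma follows with $\gamma=\min\{\gamma',\alpha\}$. \fin

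From now on $\gamma$ is the exponent of Lemma \ref{oneball}, and $\sigma$ is as in Theorem \ref{unique}. In particular $a\in W^{1,p}_{loc}$.

\begin{proposition}[Stability]\label{stab}
There is $u\in C(\bar G)$, equal to $g$ on $\partial G$, such that $u[a_m]\to u$ uniformly for every sequence $a_m\in C(\bar G,\A)$ which converges to $a$ almost everywhere in $G$.
\end{proposition}

\noindent{\bf Proof.} Fix $\theta>0$. By Lemma \ref{quasi} there are $\tilde a\in C(\bar G,\A)$ and balls $B_j$ of radii $r_j$ such that $\sum_jr_j^\gamma\leq\theta$ and $a=\tilde a$ a.e. on $G\setminus\bigcup_jB_j$. Take continuous functions $\chi_j$ with values in $[0,1]$, equal to $1$ on $B_j$ and supported in the doubled ball. Set
$$a_{m,J}=\tilde a+(a_m-\tilde a)\prod_{j\leq J}(1-\chi_j)\in C(\bar G,\A).$$
Then $a_{m,0}=a_m$, and $a_{m,J}$ coincides with $a_{m,J-1}$ outside a ball of radius $2r_J$. Summing the estimates of Lemma \ref{oneball}, we get $\sup_G|u[a_m]-u[a_{m,J}]|\leq C\theta$ for all $m$ and $J$.

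On the other hand, Alexandrov's estimate (A2) gives
$$\sup_G|u[a_{m,J}]-u[\tilde a]|\leq C\big\|(a_{m,J}-\tilde a):\nabla^2u[\tilde a]\big\|_{L^d(G)}.$$
By dominated convergence, the right hand side tends to $0$ if we let first $m\to\infty$ and then $J\to\infty$. Therefore $\limsup_m\sup_G|u[a_m]-u[\tilde a]|\leq C\theta$. Since $\theta$ is arbitrary, $u[a_m]$ is a Cauchy sequence. Interlacing two sequences shows that they have the same limit. \fin

\noindent{\bf Proof of Theorem \ref{unique}.} Let $X$ be any weak solution starting at $x\in G$, and let $\tau_G$ be its exit time from $G$. We claim that
\begin{equation}\label{exit}
\E g(X_{\tau_G})=u(x),
\end{equation}
with $u$ from Proposition \ref{stab}. As $G$ and $g$ are arbitrary, the theorem then follows from Lemma \ref{skeleton}.

Let $G'$ be a smaller concentric ball containing $x$. By (A3), the occupation measure of $X$ up to time $\tau_{G'}$ has a density $\mu$ which is positive a.e. in $G'$ and zero outside. Let $\varrho_\eta$ be a standard radial mollifier. Following the averaging used in the superposition principle \cite{Figalli}, we define
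$$a_\eta=\frac{(a\mu)\ast\varrho_\eta+\eta^3\,a\ast\varrho_\eta}{\mu\ast\varrho_\eta+\eta^3}.$$
This function is smooth and takes values in $\A$. As $\eta\to0$ it converges to $a$ almost everywhere: in $G'$ because $\mu>0$, and outside $\bar G'$ because there $\mu\ast\varrho_\eta$ eventually vanishes. Thus $u_\eta:=u[a_\eta]\to u$ uniformly.

Take $\omega\in C_c^\infty(G)$ equal to $1$ near $\bar G'$. For small $\eta$, we multiply the equation $a_\eta:\nabla^2u_\eta=0$ by $\omega\,(\mu\ast\varrho_\eta+\eta^3)$ and integrate. After two integrations by parts,
$$\int\big((a\mu)\ast\varrho_\eta\big):\nabla^2u_\eta\,\d x=-\eta^3\int u_\eta\sum_{i,j}\partial_i\partial_j\big(\omega\,(a^{ij}\ast\varrho_\eta)\big)\,\d x=O(\eta).$$
By It\^o's formula, the left hand side equals
$$2\,\E(u_\eta\ast\varrho_\eta)(X_{\tau_{G'}})-2\,(u_\eta\ast\varrho_\eta)(x).$$
Letting $\eta\to0$ we obtain $\E u(X_{\tau_{G'}})=u(x)$. Letting $G'\uparrow G$ gives \eqref{exit}. \fin

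Theorems \ref{main} and \ref{unique} combine as follows.

\begin{corollary}
Let $d\geq3$. Let $p(\Lambda)$ be the infimum of the exponents $p\geq1$ such that uniqueness in law holds for every $\sigma\in W^{1,p}_{loc}$ satisfying \eqref{ell}. Then $p(\Lambda)<d$ for every $\Lambda$, and $p(\Lambda)\uparrow d$ as $\Lambda\to\infty$.
\end{corollary}

\section{Appendix}

We first state the classical results used above. Here $G$ is a ball and $\A$ is as in Section 5.

\begin{itemize}
\item[(A1)] For $a'\in C(\bar G,\A)$ and smooth $g$, the problem $a':\nabla^2u=0$, $u|_{\partial G}=g$, has a unique solution in $W^{2,d}(G)$ \cite[Theorem 9.15]{GT}. There is $\alpha=\alpha(d,\Lambda)\in(0,1)$ such that $\|u\|_{C^\alpha(\bar G)}\leq C(d,\Lambda,G,g)$ \cite[Section 4.3]{CC}.

\item[(A2)] For measurable $a'$ with values in $\A$ and $w\in W^{2,d}_{loc}(G)\cap C(\bar G)$, one has
$$\sup_G|w|\leq\sup_{\partial G}|w|+C(d,\Lambda,G)\,\|a':\nabla^2w\|_{L^d(G)}.$$
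Solutions of $a':\nabla^2w=0$ obey the maximum principle, and nonnegative ones obey Harnack's inequality with a constant depending only on $d$ and $\Lambda$ \cite[Chapter 9]{GT}.

\item[(A3)] Let $X$ be a weak solution of \eqref{SDE} under \eqref{ell}. Krylov's estimates \cite[Chapter 2]{Krylov80} state that
$$\E\int_0^{t_0}|f(t,X_t)|\,\d t\leq C\|f\|_{L^{d+1}},\qquad\E\int_0^{\tau_G}|f(X_t)|\,\d t\leq C\|f\|_{L^d(G)}.$$
If $X_0=x\in G$, the occupation measure up to $\tau_G$ is in fact equivalent to the Lebesgue measure on $G$. To see this, let $S\subset G$ have positive measure. Let $w\in W^{2,d}_{loc}(G)\cap C(\bar G)$ solve Pucci's equation $\min_{\xi\in\A}\frac12\xi:\nabla^2w=-{\bf 1}_S$ with zero boundary values \cite[Section 3]{CCKS}. Then $w>0$ in $G$ by the strong maximum principle. It\^o's formula for $W^{2,d}$ functions \cite[Section 2.10]{Krylov80} gives $\E\int_0^{\tau_G}{\bf 1}_S(X_t)\,\d t\geq w(x)>0$.

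\item[(A4)] Under \eqref{ell}, if $O$ is a nonempty open set and $|X_0|\leq R$, then $\P(X_1\in O)\geq c(d,\Lambda,O,R)>0$ \cite[Section I.8]{Bass}.
\end{itemize}

The next lemma is a standard form of the quasi-continuity of Sobolev functions.

\begin{lemma}\label{quasi}
Let $a\in W^{1,p}_{loc}(\R^d,\A)$, $p\geq1$, and let $\gamma>0$ satisfy $p>d-\gamma$. For every $\theta>0$ there are $\tilde a\in C(\bar G,\A)$ and countably many balls $B_j$ of radii $r_j$ such that $\sum_jr_j^\gamma\leq\theta$ and $a=\tilde a$ a.e. on $G\setminus\bigcup_jB_j$.
\end{lemma}

\noindent{\bf Proof.} For $t>0$ let $S$ be the set of $x\in\bar G$ such that
$$\int_{B(x,r)}|\nabla a|^p\,\d x'\leq t\,r^\gamma\quad\mbox{for all }0<r\leq1.$$
This set is compact. By Vitali's covering lemma, $\bar G\setminus S$ is covered by balls with $\sum_jr_j^\gamma\leq C(a,G)/t$, which is at most $\theta$ for large $t$. For $x\in S$, Poincar\'e's inequality shows that the averages of $a$ over $B(x,r)$ and $B(x,r/2)$ differ by at most $Ct^{1/p}r^{(p+\gamma-d)/p}$. So the averages over $B(x,2^{-l})$ converge uniformly on $S$. The limit is continuous on $S$ and equals $a$ almost everywhere there. We extend it continuously to $\bar G$ and compose with the nearest point projection onto $\A$. \fin

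\begin{lemma}\label{skeleton}
Assume \eqref{ell}. Suppose that, for all $x\in\R^d$ and $r>0$, all weak solutions of \eqref{SDE} starting at $x$ have the same exit distribution $\pi_r(x,\cdot)$ from $B(x,r)$. Then uniqueness in law holds for every initial distribution.
\end{lemma}

\noindent{\bf Proof.} The time change by $\int_0^t{\rm tr}\,a(X_u)\,\d u$ is a bijection between the solutions of the martingale problems for $a$ and for $a/{\rm tr}\,a$, and it preserves exit distributions \cite[Section 6.5]{SV}. We may therefore assume ${\rm tr}\,a=1$. By (A3), weak limits of solutions are solutions, so $\pi_r(x,\cdot)$ is weakly continuous in $x$.

Let $X$ be a solution. Put $\tau_0=0$, and let $\tau_{j+1}$ be the first exit time from $B(X_{\tau_j},r)$ after $\tau_j$. The conditional law of $X_{\tau_j+\cdot}$ given the past is almost surely a solution starting at $X_{\tau_j}$ \cite[Sections 6.1--6.2]{SV}. Hence $(X_{\tau_j})_{j\geq0}$ is a Markov chain with kernel $\pi_r$, and its law depends only on the law of $X_0$.

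Since ${\rm tr}\,a=1$, the increment $\tau_{j+1}-\tau_j$ has conditional mean $r^2$. At every intermediate time the expected remaining time is at most $r^2$, so the conditional second moment of the increment is at most $2r^4$. Thus $\E(\tau_j-jr^2)^2\leq2jr^4$. As $r\to0$ we get $\tau_{\lfloor t/r^2\rfloor}\to t$, and so $X_{\tau_{\lfloor t/r^2\rfloor}}\to X_t$ in probability for each $t$. This determines the finite dimensional distributions of $X$. \fin

\end{document}
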